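\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Cl}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Int}{Int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Nonconvex viscous Hamilton--Jacobi equations]{A metric approach to the homogenization\\ of nonconvex viscous Hamilton--Jacobi equations\\ in logarithmically mixing media}
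\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that viscous Hamilton--Jacobi equations with a general nonconvex superlinear Hamiltonian homogenize almost surely in every dimension $N\ge2$, provided the medium decorrelates at scale $r$ at the rate $(\log r)^{-\beta}$ for some $\beta>N$. We show by an example that this can fail for $\beta=1$. The proof rests on the positivity of a random descent rate, which resembles the nondegeneracy of the stable norm of the convex theory and makes sense for any equation with a comparison principle. The localized obstructions to descent are described by convex sets of momenta and are compared by means of their support functions.
\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to prove the homogenization of the viscous Hamilton--Jacobi equation
\begin{equation}\label{HJ}
\partial_tu^\eps-\eps\tr\big(A(x/\eps,\omega)D^2u^\eps\big)+H(x/\eps,Du^\eps,\omega)=0\quad\text{in }\R^N\times(0,+\infty)
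\end{equation}
in a mixing random medium of dimension $N\geq2$, with no convexity or other geometric condition on $H$. Our argument shares some features with the metric analysis that Davini and Siconolfi \cite{DS} developed for convex equations of first order.

The matrix $A$ has a bounded Lipschitz square root and may degenerate, while $H$ is superlinear in the momentum. If $H$ is convex, ergodicity suffices for homogenization: see \cite{RT,Sou} for the inviscid case and \cite{AT14,KRV,LS} for the viscous one. The same holds without convexity when $N=1$ \cite{D24,Jin,KY}. In higher dimension it does not, as was discovered by Ziliotto \cite{Z}, see also \cite{FS}. Feldman, Fermanian and Ziliotto \cite{FFZ} gave a viscous counterexample. Jin \cite{Jin} has recently shown that viscosity can even destroy homogenization, for a quasiconvex Hamiltonian whose inviscid equation homogenizes.

One is thus led to ask whether decay of correlations can take the place of convexity. The closest result is due to Armstrong and Cardaliaguet \cite{AC}. They prove homogenization, with a rate, under finite range of dependence, when $H$ is positively homogeneous in the momentum. Cardaliaguet and Souganidis \cite{CS} obtain homogenization in probability for certain radially symmetric models. For first order equations with finite range of dependence, Hamiltonians with star--shaped sublevels are treated in \cite{FS} and those of oriented differential games in \cite{DSZ}. For a general viscous equation the question was open, to our knowledge, even when $A$ is the identity and $H(x,p,\omega)=h(p)-V(x,\omega)$ with an i.i.d.\ potential.

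We answer it in the affirmative, under a hypothesis much weaker than finite range of dependence. We only ask that the correlation between an event in a ball of radius $r$ and an event in a surrounding annulus of comparable size be $O((\log r)^{-\beta})$ for some $\beta>N$. Then \eqref{HJ} homogenizes almost surely, see Theorem \ref{main}. The logarithmic scale is the right one, since homogenization can fail for $\beta=1$, see Example \ref{example}. We leave the range $1<\beta\le N$ undecided, and we obtain no rate of convergence. The underlying statement on discounted equations, Theorem \ref{cell}, also applies to quasilinear and Isaacs operators whose discounted solutions are equi--Lipschitz.

In \cite{DS} an intrinsic random semidistance is attached to each level of the Hamiltonian, and its stable norm is shown to be nondegenerate above the critical value. Nondegeneracy is exploited through the Lax formula. Starting from any point, a solution decreases at a linear rate until the Aubry set is met, so it cannot be sublinear if that set is empty. For our equations there is no semidistance, but this last property still makes sense. We call {\em descent rate} the slope at which all supersolutions of a given level, tilted by a momentum $p$, are forced to decrease at a given scale. Subsolutions give a symmetric notion. Descents can be concatenated, and this stands in for the triangle inequality.

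The analysis then goes in two directions. First, we show that a descent rate which is positive with high probability, and large with positive probability, becomes large with high probability at a bigger scale. Indeed a descending path either wiggles, and is then long, or is straight, and then meets a steep region. The mechanism is akin to the one behind the absence of directed fractal percolation \cite{Ch} and the tortuosity bounds of \cite{AB}. Moving $p$ by small steps, we deduce that every long range of scales contains one at which the equation is almost deterministic, see Theorem \ref{limit}.

Secondly, we show that the resulting limit Hamiltonians cannot oscillate with the scale. The difficulty is that a single localized defect may have a macroscopic effect, as already happens for convex periodic equations \cite{AL}. Defects that stop the descent play the role of the Aubry set. To each of them we associate a convex set of momenta, and we use its support function as a stable norm centered at the defect. Comparison with these cones shows that, if such defects were frequent, some limit Hamiltonian would have simpler sublevels than the one we started from. We exclude this by starting from the simplest one. The other defects are absorbed by a multiscale induction of the kind familiar in percolation theory.

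Section \ref{pre} contains the notation and the mixing condition. In Section \ref{equations} we list the hypotheses on the equation and some standard consequences, whose proofs are deferred to the Appendix. Descent rates are studied in Section \ref{rates} and defects in Section \ref{defects}. In Section \ref{final} we prove the homogenization theorems and give the counterexample.

\section{Preliminaries}\label{pre}

The following notation is in force everywhere.
\[
\begin{array}{ll}
N & \text{an integer greater than or equal to $2$}\\
\ell & \text{a fixed integer with $\ell\ge4(2+\sqrt N)$}\\
B_r(x),\ B_r & \text{the closed balls of radius $r$ centered at $x$ and at $0$}\\
Q_r(z) & \text{the cube $z+[0,r]^N$, with {\em corner} $z$}\\
\mathrm{Sym}(N) & \text{the symmetric $N\times N$ matrices}\\
D^-w,\ D^+w & \text{the Fr\'echet sub and superdifferential of $w$}\\
\sigma_K & \text{the support function of a compact convex set $K$}
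\end{array}
\]
Sub and supersolutions are meant in the viscosity sense \cite{CIL}. The letter $C$ denotes constants that may change from line to line.

If $W$ is $\kappa$--Lipschitz near $0$, then $K=D^-W(0)$ is a compact convex subset of $B_\kappa$. When it is nonempty, covering it by finitely many small balls we get
\begin{equation}\label{subdiff}
W(x)\ge W(0)+\sigma_K(x)-o(|x|).
\end{equation}
Every convex body is a Hausdorff limit of strictly convex ones. For a strictly convex body $K$, the function $\sigma_K$ is of class $C^1$ outside the origin and its gradient takes values in $\partial K$, see \cite{Sch}.

Let $(\Omega,\F,\PP)$ be a probability space with a measure preserving group $(\tau_z)_{z\in\Z^N}$. We consider a function $F:\R^N\times\R^N\times\mathrm{Sym}(N)\times\Omega\to\R$, continuous in the first three variables, measurable in $\omega$ and {\em stationary}:
\[
F(x+z,p,X,\omega)=F(x,p,X,\tau_z\omega)\qquad\text{for }z\in\Z^N.
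\]
Stationarity with respect to $\R^N$ is a special case. We usually omit $\omega$. For $U\subset\R^N$, we let $\F(U)$ be the $\sigma$--algebra generated by the variables $F(x,p,X,\cdot)$ with $x\in U$.

\begin{definition}\label{mixing}
The medium is {\em logarithmically mixing of order $\beta>0$} if for every $M>2$ there is $C_M$ such that
\[
|\PP(E\cap E')-\PP(E)\PP(E')|\le C_M(\log r)^{-\beta}
\]
for all $r\ge3$, $E\in\F(B_r)$ and $E'\in\F(B_{Mr}\setminus B_{2r})$.
\end{definition}

Media with finite range of dependence have this property for every $\beta$. We assume it from now on for some $\beta>0$. The restriction $\beta>N$ enters only in Section \ref{final}.

Let $z_1,\dots,z_k\in\Z^N$ have mutual distances in $[4r,Mr]$, and let $E_i\in\F(B_r(z_i))$. Stationarity and induction on $k$ give
\begin{equation}\label{product}
\PP(E_1\cap\dots\cap E_k)\le\PP(E_1)\cdots\PP(E_k)+k\,C_{M+1}(\log r)^{-\beta}.
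\end{equation}
We say that an event or a random variable is {\em attached} to $Q_r(z)$ if it is measurable with respect to $\F(B_{\ell r/4}(z))$. This ball contains the $2r$--neighborhood of the cube. Thus \eqref{product} applies to events attached to cubes of side $r$ whose corners are integer points at least $\ell r$ apart.

\section{Stochastic viscous equations}\label{equations}

We require the following conditions on $F$, with constants independent of $\omega$.
\begin{itemize}
\item[(F1)] $F(x,p,0,\omega)$ is bounded when $p$ is bounded, and tends to $+\infty$ as $|p|\to+\infty$, uniformly in $(x,\omega)$.
\item[(F2)] $F$ is nonincreasing in $X$, and for every $\kappa>0$ there is $C$ such that
\[
F(y,q,Y)-F(x,p,X)\le C(k\zeta^2+\zeta+\theta),\qquad\zeta:=|x-y|+|p-q|,
\]
whenever $p,q\in B_\kappa$, $k,\theta>0$ and
\begin{equation}\label{matrix}
\langle X\xi,\xi\rangle-\langle Y\xi',\xi'\rangle\le k|\xi-\xi'|^2+\theta|\xi|^2\quad\text{for all }\xi,\xi'\in\R^N.
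\end{equation}
\item[(F3)] For every $P>0$ there is $\kappa_P\ge P$ such that, for $|p|\le P$ and $r\ge1$, the equation
\begin{equation}\label{discount}
v/r+F(x,p+Dv,D^2v)=0\quad\text{in }\R^N
\end{equation}
has a bounded solution $v$ with $v$ and $\langle p,\cdot\rangle+v$ both $\kappa_P$--Lipschitz.
\end{itemize}

Equation \eqref{HJ} corresponds to $F=-\tr(A(x,\omega)X)+H(x,p,\omega)$. For it we make the customary assumptions, with constants $\alpha>1$ and $\Gamma\ge1$:
\begin{itemize}
\item[(A)] $A=\Sigma\Sigma^T$, where $|\Sigma|\le\Gamma$ and $\Sigma(\cdot,\omega)$ is $\Gamma$--Lipschitz, in the Frobenius norm;
\item[(H1)] $\Gamma^{-1}|p|^\alpha-\Gamma\le H(x,p,\omega)\le\Gamma(1+|p|^\alpha)$;
\item[(H2)] $|H(x,p,\omega)-H(y,p,\omega)|\le\Gamma(1+|p|^\alpha)|x-y|$;
\item[(H3)] $|H(x,p,\omega)-H(x,q,\omega)|\le\Gamma(1+|p|+|q|)^{\alpha-1}|p-q|$.
\end{itemize}
The next three statements are proved in the Appendix.

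\begin{prop}\label{standard}
Conditions {\em (A)} and {\em (H1)--(H3)} imply {\em (F1)--(F3)}.
\end{prop}

By an {\em $a$--subsolution} or {\em $a$--supersolution} we mean a sub or supersolution of $F(x,Du,D^2u)=a$. On a closed ball, the inequality is only required in the interior.

\begin{lemma}\label{strict}
Given $\kappa,\gamma>0$, there are $\rho,\bar r>0$ with the following property. If $r\ge\bar r$, $u$ is an $a$--subsolution and $w$ is an $(a+\gamma)$--supersolution on $B_r(x)$, both $\kappa$--Lipschitz, then
\[
\max_{\partial B_r(x)}(u-w)\ge(u-w)(x)+\rho r.
\]
\end{lemma}

\begin{lemma}\label{hlemma}
The bounded Lipschitz solution $v$ of \eqref{discount} is unique, and $h_r(x,p,\omega):=-v(x)/r$ is measurable in $\omega$ and stationary. It satisfies
\begin{equation}\label{hbound}
\inf_{x,\omega}F(x,p,0,\omega)\le h_r(\cdot,p,\cdot)\le\sup_{x,\omega}F(x,p,0,\omega)
\end{equation}
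and, for $p,q\in B_P$,
\begin{equation}\label{hlip}
|h_r(x,p)-h_r(y,q)|\le\kappa_P|x-y|/r+C_P|p-q|.
\end{equation}
\end{lemma}

Note that the function
\[
u_r(x,p):=\langle p,x\rangle-r\,h_r(x,p)\qquad\text{solves}\qquad F(x,Du,D^2u)=h_r(x,p).
\]
By \eqref{hlip}, the values of $h_r(\cdot,p)$ on $B_{Tr}$ are determined, up to a given error and for large $r$, by those at a bounded number of integer points. Hence, if $r_n\to+\infty$ and $T,\gamma>0$,
\begin{equation}\label{spread}
\PP\big(h_{r_n}(0,p)>m\big)\to0\quad\Longrightarrow\quad\PP\Big(\sup_{B_{Tr_n}}h_{r_n}(\cdot,p)>m+\gamma\Big)\to0,
\end{equation}
and similarly for lower bounds.

On the Cauchy problem we need the following deterministic facts, see \cite[Proposition 2.3, Theorems 2.8 and 3.1]{DK} and \cite[Proposition 1.4]{D19}.

\begin{theorem}\label{cauchy}
Assume {\em (A)} and {\em (H1)--(H3)}, and fix $\omega$.
\begin{itemize}
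\item[\em(i)] For every uniformly continuous initial datum, \eqref{HJ} has a unique uniformly continuous solution. It is Lipschitz if the datum is linear.
\item[\em(ii)] Let $u,w$ be a continuous sub and supersolution on $\R^N\times[0,T]$, at bounded distance from the same linear function, one of them being Lipschitz in $x$. If $u\le w$ at $t=0$, then $u\le w$.
\item[\em(iii)] Let $\overline H$ be continuous and coercive. Suppose that, for every $p$, the solution with datum $\langle p,x\rangle$ converges locally uniformly to $\langle p,x\rangle-t\overline H(p)$ as $\eps\to0$. Then, for every uniformly continuous datum, $u^\eps$ converges locally uniformly to the uniformly continuous solution of $\partial_tu+\overline H(Du)=0$ with that datum.
\end{itemize}
\end{theorem}

\section{Descent rates}\label{rates}

Fix $\kappa>0$. For $a\in\R$, $p\in B_\kappa$ and a closed ball $B$, we set
\begin{align*}
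\Cl^+_{a,p}(B)&:=\{w-\langle p,\cdot\rangle:\ w\text{ is a $\kappa$--Lipschitz $a$--supersolution on }B\},\\
\Cl^-_{a,p}(B)&:=\{\langle p,\cdot\rangle-u:\ u\text{ is a $\kappa$--Lipschitz $a$--subsolution on }B\}.
\end{align*}
We call each $\Cl^\pm_{a,p}$ a {\em class}. Classes are stable under restriction, and their elements are $2\kappa$--Lipschitz.

\begin{definition}
The {\em descent rate} of a class $\Cl$ at the point $x$ and scale $r$ is
\[
\lambda_\Cl(x,r):=\inf_{f\in\Cl(B_{2r}(x))}\ \max_{r\le|y-x|\le2r}\frac{f(x)-f(y)}{|y-x|},
\]
where $\inf\emptyset=+\infty$. We also set $\Lambda_\Cl(z,r):=\inf_{x\in Q_r(z)}\lambda_\Cl(x,r)$.
\end{definition}

By the Ascoli Theorem and the stability of viscosity inequalities, these quantities are lower semicontinuous functions of the restriction of $F$ to the relevant ball, for local uniform convergence. So $\lambda_\Cl(x,r)$ is $\F(B_{2r}(x))$--measurable and $\Lambda_\Cl(z,r)$ is attached to $Q_r(z)$. Both are stationary. Moreover
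\begin{equation}\label{tilt}
\lambda_{\Cl^\pm_{a,p}}\ge\lambda_{\Cl^\pm_{a,q}}-|p-q|.
\end{equation}

\begin{remark}
Let $F=H(x,p,\omega)$ be convex as in \cite{DS}, let $a>\min\overline H$, and let $S_a$ and $\phi_a$ be the intrinsic semidistance and its stable norm. A supersolution $w$ dominates the Lax formula built on its boundary values, so $w(0)\ge w(y)+S_a(y,0)$ for some $y\in\partial B_r$. Therefore
\[
\liminf_{r\to+\infty}\lambda_{\Cl^+_{a,p}}(0,r)\ge\min_{|e|=1}\big(\phi_a(e)-\langle p,e\rangle\big).
\]
In this sense a positive descent rate extends the nondegeneracy of the stable norm.
\end{remark}

Let $R\ge2r$, $f\in\Cl(B_{2R}(x))$ and $\eta>0$. If $x'\in B_R(x)$ and $\lambda_\Cl(x',r)\ge\eta$, there is $x''$ with
\[
r\le|x''-x'|\le2r,\qquad f(x')-f(x'')\ge\eta|x''-x'|.
\]
We call the passage from $x'$ to $x''$ a {\em step} of scale $r$ and rate $\eta$. A {\em chain} is a succession of steps, stopped at the first vertex $y$ with $|y-x|\ge R$. It is finite because $f$ is bounded, and $|y-x|\le R+2r$. Summing along a chain we obtain
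\begin{equation}\label{chain}
\lambda_\Cl(\cdot,r)\ge\eta\ \text{ on }B_R(x)\quad\Longrightarrow\quad\lambda_\Cl(x,R)\ge\eta.
\end{equation}

The next two lemmas relate descent rates to the discounted equation.

\begin{lemma}\label{htorate}
Given $\gamma>0$, there are $\rho,c_0>0$ and $\theta\in(0,1)$ such that the following holds for all $p\in B_\kappa$, $m\in\R$ and $\Cl=\Cl^+_{m+\gamma,p}$.
\begin{itemize}
\item[\em(i)] If $r_n\to+\infty$ and $\PP(h_{r_n}(0,p)>m)\to0$, then $\PP(\Lambda_\Cl(0,\lceil r_n/\theta\rceil)<\rho)\to0$.
\item[\em(ii)] For all large $s$, $\ \PP(\lambda_\Cl(0,s)\ge\rho)\ge c_0\,\PP(h_{s/\theta}(0,p)\le m)$.
\end{itemize}
The same is true for $\Cl=\Cl^-_{m-\gamma,p}$, with the inequalities between $h$ and $m$ reversed.
\end{lemma}

\begin{proof}
Let $\kappa'\ge\kappa$ be the constant in (F3) for $P=\kappa$, let $C_0$ bound $|h_r|$ for $p\in B_\kappa$, and write $v=-rh_r(\cdot,p)$. Let $2\rho$ be the constant that Lemma \ref{strict} associates with $\kappa'$ and $\gamma/2$. We take $\theta<\min\{1,\rho/(2C_0),\gamma/(4\kappa')\}$.

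Suppose that $s$ is large and $h_r(\cdot,p)\le m+\gamma/2$ on $B_s(x)$. For $f\in\Cl(B_{2s}(x))$, Lemma \ref{strict}, applied to $u_r(\cdot,p)$ and $f+\langle p,\cdot\rangle$, gives $y\in\partial B_s(x)$ with
\begin{equation}\label{basic}
f(x)-f(y)\ge2\rho s-\big(v(y)-v(x)\big).
\end{equation}
If $s\ge r/\theta$, then $\osc v\le2C_0r\le\rho s$. So (i) follows from \eqref{basic} and \eqref{spread}.

For (ii), let $r=s/\theta$ and assume $h_r(0,p)\le m$. Let $x_1$ maximize $v-\frac\rho2|\cdot|$. Then
\[
|x_1|\le4C_0r/\rho,\qquad h_r(x_1,p)\le m,\qquad v\le v(x_1)+\tfrac\rho2|\cdot-x_1|.
\]
By the choice of $\theta$, we have $h_r(\cdot,p)\le m+\gamma/2$ on $B_{2s}(x_1)$. Put $\vartheta=\rho/(2\kappa'+\rho)$. If $|x-x_1|\le\vartheta s$ and $|y-x|=s$, then
\[
v(y)-v(x)\le\kappa'\vartheta s+\tfrac\rho2(1+\vartheta)s=\rho s,
\]
so $\lambda_\Cl(x,s)\ge\rho$ by \eqref{basic}. For large $s$, the ball $B_{4C_0r/\rho}$ is covered by a bounded number of balls of radius $\vartheta s$ with integer centers. A union bound and stationarity give (ii).

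For the classes $\Cl^-$, replace $v$ by $-v$.
\end{proof}

\begin{lemma}\label{ratetoh}
Let $|p|\le P$, $\kappa\ge\kappa_P$ and $\eta>0$. There is $C$, depending only on $P$, $\eta$ and the bounds in {\em (F1)}, such that
\begin{align*}
\lambda_{\Cl^+_{b,p}}(\cdot,s)\ge\eta\ \text{ on }B_{Cr}(x)\quad&\Longrightarrow\quad h_r(x,p)\le b+2\kappa s/r,\\
\lambda_{\Cl^-_{a,p}}(\cdot,s)\ge\eta\ \text{ on }B_{Cr}(x)\quad&\Longrightarrow\quad h_r(x,p)\ge a-2\kappa s/r.
\end{align*}
\end{lemma}

\begin{proof}
Let $v=-rh_r(\cdot,p)$ and choose $C$ so that $\osc v\le C\eta r$. If $h_r(x',p)>b+2\kappa s/r$, then $v\in\Cl^+_{b,p}(B_{2s}(x'))$. If this happened at $x'=x$, we could perform infinitely many steps of scale $s$ and rate $\eta$ for $v$, starting from $x$. Indeed $h_r(\cdot,p)$ increases at each step, and the vertices stay within distance $\osc v/\eta$ of $x$. This contradicts the boundedness of $v$. The second implication is symmetric.
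\end{proof}

We will work on long ranges of scales.

\begin{definition}
A {\em window} is a sequence of intervals $I_n=[r_n,R_n]$, indexed by an infinite subset of $\N$, with $r_n\to+\infty$ and $R_n/r_n\to+\infty$. A {\em subwindow} is a window $(I_n')$, indexed by a subset of the indices, with $I_n'\subset I_n$. For $\eta>0$, a class $\Cl$ is {\em $\eta$--nondegenerate} on $(I_n)$ if
\[
\max_{r\in I_n\cap\N}\PP\big(\Lambda_\Cl(0,r)<\eta\big)\to0.
\]
\end{definition}

\begin{remark}\label{onescale}
Nondegeneracy passes to subwindows. Conversely, suppose that $\PP(\Lambda_\Cl(0,s_n)<\eta)\to0$ for some integers $s_n\ge r_n$ with $s_n=o(R_n)$. By \eqref{chain} and a union bound,
\[
\PP(\Lambda_\Cl(0,R)<\eta)\le C(R/s_n)^N\,\PP(\Lambda_\Cl(0,s_n)<\eta)\qquad\text{for }R\ge2s_n.
\]
So $\Cl$ is $\eta$--nondegenerate on the subwindow $[2s_n,k_ns_n]$ if $k_n$ diverges slowly enough.
\end{remark}

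\begin{prop}\label{gain}
Let $\Cl$ be $\eta_0$--nondegenerate on a window $(I_n)$. Assume that, for some $\rho,c>0$,
\[
\PP(\lambda_\Cl(0,s)\ge\rho)\ge c\qquad\text{for all }n\text{ and }s\in I_n\cap\N.
\]
Then $\Cl$ is $\rho/2$--nondegenerate on a subwindow.
\end{prop}

\begin{proof}
We find $g>0$, depending only on $\eta_0,\rho,c,\kappa,N$, such that $\eta$--nondegeneracy with $\eta\in[\eta_0,\rho/2]$ implies $(\eta+g)$--nondegeneracy on a subwindow. Finitely many repetitions then prove the statement.

We drop the subscript $\Cl$. Let $r$ be the least integer in $I_n$, and set
\[
\vartheta=\frac{\rho}{4(4\kappa+\rho)},\qquad s=\lceil4/\vartheta\rceil\,r,\qquad R=Ms,\qquad R'=M'R,
\]
where $M\ge20$ and $M'\ge6\ell$ are integers, for the moment independent of $n$.

\smallskip
{\em Step 1.} Call $\xi\in\Z^N$ {\em steep} if $\lambda(\xi,s)\ge\rho$. Call a cube $Q_R(z)$, $z\in R\Z^N$, {\em rich} if every segment of length $R/2$ issuing from a point of the cube passes within $\vartheta s$ of a steep point. This event is attached to $Q_R(z)$.

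These segments can be approximated, to within $\vartheta s/2$, by a family of at most $CM^{2N}$ of them. For large $n$ we can pick, within $\vartheta s/2$ of each segment of the family, $\lfloor M/20\rfloor$ integer points at mutual distance at least $8s$. By \eqref{product},
\[
\delta:=\limsup_n\PP(Q_R(0)\text{ is not rich})\le CM^{2N}(1-c)^{\lfloor M/20\rfloor}.
\]
So $\delta$ is as small as we wish if $M$ is large.

\smallskip
{\em Step 2.} We claim that there is $g_1>0$, depending also on $M$, such that $\lambda(x,R)\ge\eta+g_1$ whenever $x$ lies in a rich cube and $\lambda(\cdot,r)\ge\eta$ on $B_R(x)$.

Let $f\in\Cl(B_{2R}(x))$. Take a chain of scale $r$ and rate $\eta$ from $x$, with endpoint $y$, and put $g_0=(\vartheta/4M)^2$. If the length of the chain is at least $|y-x|+g_0R$, then
\[
f(x)-f(y)\ge(\eta+\eta_0g_0/2)\,|y-x|.
\]
Otherwise the polygonal line lies in an ellipsoid with foci $x,y$ and minor semiaxes at most $2\sqrt{g_0}\,R=\vartheta s/2$. It crosses every hyperplane orthogonal to $[x,y]$ at a point of this segment. Hence each point of $[x,y]$ is within $\vartheta s/2+2r\le\vartheta s$ of a vertex. By richness, some vertex $x'$ is within $2\vartheta s$ of a steep point $\xi\in B_{R/2+s}(x)$. Let $\xi'$ be reached from $\xi$ by a step of scale $s$ and rate $\rho$. Since $\eta\le\rho/2$,
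\begin{align*}
f(x')-f(\xi')&\ge\rho|\xi'-\xi|-4\kappa\vartheta s\\
&\ge\eta|\xi'-x'|+\rho s/2-(4\kappa+\rho)\vartheta s=\eta|\xi'-x'|+\rho s/4.
\end{align*}
As $|\xi'-x|<R$, we can restart a chain of scale $r$ and rate $\eta$ from $\xi'$. Its endpoint $y'$ satisfies
\[
f(x)-f(y')\ge\eta|y'-x|+\rho s/4\ge\big(\eta+\rho/(8M)\big)|y'-x|.
\]
The claim follows with $g_1=\min\{\eta_0g_0/2,\rho/(8M)\}$.

\smallskip
{\em Step 3.} With probability tending to $1$ we have $\lambda(\cdot,r)\ge\eta$ on $B_{\ell R'}$. On this event, let $x\in Q_{R'}(0)$ and $f\in\Cl(B_{2R'}(x))$. By \eqref{chain} and Step 2 there is a chain $x=x_0,\dots,x_k$ of scale $R$, with $|x_k-x|\ge R'$, whose steps have rate $\eta+g_1$ when they start in a rich cube and rate $\eta$ otherwise.

Put $i_0=0$, and let $i_{j+1}-1$ be the last index $i$ with $|x_i-x_{i_j}|\le2\ell R$. The points $x_{i_j}$ are more than $2\ell R$ apart, and consecutive ones are at most $3\ell R$ apart. Hence $i_j$ is defined and smaller than $k$ for $0\le j<J:=\lfloor M'/(3\ell)\rfloor$. Choose $z_j\in R\Z^N$ with $x_{i_j}\in Q_R(z_j)$. These corners are at least $\ell R$ apart, and consecutive ones at most $4\ell R$ apart. The number of possible sequences $(z_0,\dots,z_{J-1})$ is at most $(M'+2)^NC_N^J$, where $C_N$ depends only on $N$.

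For a given sequence, by \eqref{product}, the probability that at least half of its cubes are not rich has upper limit at most $2^J\delta^{J/2}$. We fix $M$ so that $2C_N\sqrt\delta\le1/2$. If every sequence has at least $J/2$ rich cubes, then
\[
f(x)-f(x_k)\ge\eta|x_k-x|+g_1RJ/2\ge(\eta+g)|x_k-x|,\qquad g:=g_1/(24\ell).
\]
Consequently
\[
\limsup_n\PP\big(\Lambda(0,R')<\eta+g\big)\le(M'+2)^N2^{-J}.
\]
The constant $g$ does not depend on $M'$. We let $M'$ diverge slowly with $n$ and conclude by Remark \ref{onescale}.
\end{proof}

\begin{prop}\label{alternative}
Let $a<b$, let $P$ be such that $F(x,q,0)>b$ for $|q|\ge P$, and let $\kappa\ge\kappa_P$. For every $p\in B_P$ and every window, one of the classes $\Cl^+_{b,p}$, $\Cl^-_{a,p}$ is $\eta$--nondegenerate on a subwindow, for some $\eta>0$.
\end{prop}

\begin{proof}
Let $m=(a+b)/2$, and let $\rho,\theta$ be given by Lemma \ref{htorate} for $\gamma=(b-a)/2$. Choose $p_0,\dots,p_k=p$ in $B_P$ with $|p_0|=P$ and $|p_{j+1}-p_j|\le\rho/4$. We prove the assertion for each $p_j$ by induction, always with $\eta=\rho/2$. Since $h_r(0,p_0)\ge b$, it holds for $p_0$ by Lemma \ref{htorate}(i) and Remark \ref{onescale}.

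Suppose that $\Cl^+_{b,p_j}$ is $\rho/2$--nondegenerate on the subwindow $[r_n,R_n]$, the other case being symmetric. By \eqref{tilt}, $\Cl^+_{b,p_{j+1}}$ is $\rho/4$--nondegenerate on it. Consider
\[
c_n:=\inf\big\{\PP(h_r(0,p_{j+1})\le m):\ r_n\le r\le\sqrt{r_nR_n}\big\}.
\]
If $\liminf c_n=0$, then $\Cl^-_{a,p_{j+1}}$ is $\rho$--nondegenerate on a subwindow, by Lemma \ref{htorate}(i) and Remark \ref{onescale}. Otherwise, by Lemma \ref{htorate}(ii), Proposition \ref{gain} applies to $\Cl^+_{b,p_{j+1}}$ on $[r_n,\theta\sqrt{r_nR_n}]$ for large $n$. This class is then $\rho/2$--nondegenerate on a subwindow.
\end{proof}

We call a deterministic function $G:\R^N\to\R$ a {\em limit Hamiltonian} if, for some sequence $r_n\to+\infty$,
\[
h_{r_n}(0,p)\to G(p)\quad\text{in probability, for every }p.
\]
Such a function inherits \eqref{hbound} and the Lipschitz bound in \eqref{hlip}. By \eqref{hlip} and \eqref{spread}, the supremum of $|h_{r_n}-G|$ on $B_{r_n}\times B_P$ tends to $0$ in probability, for every $P$.

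\begin{theorem}\label{limit}
For every window $(I_n)$ there is a limit Hamiltonian which is attained, along a subsequence, at scales belonging to $I_n$.
\end{theorem}

\begin{proof}
Fix $p$ and $\delta>0$, and let $i_0\in\N$ satisfy $(i_0-2)\delta>\sup_{r,\omega}|h_r(0,p)|$. We apply Proposition \ref{alternative} successively to the pairs $(a,b)=(i\delta,(i+1)\delta)$, $|i|\le i_0$, with $P$ and $\kappa$ large. This selects one class for each $i$, and all of them are $\eta$--nondegenerate on a common subwindow. Let $s_n$ be the least integer of its $n$--th interval.

If $k_n$ diverges slowly, then with probability tending to $1$ all the selected classes satisfy $\lambda(\cdot,s_n)\ge\eta$ on $B_{k_n^3s_n}$. On this event, for large $n$ and $r\in[k_ns_n,k_n^2s_n]$, Lemma \ref{ratetoh} yields for each $i$ one of the inequalities
\[
h_r(0,p)\le(i+2)\delta,\qquad h_r(0,p)\ge(i-1)\delta,
\]
and which one is not random. It must be the first for $i=i_0$ and the second for $i=-i_0$. Hence there is a deterministic $i$ with $|h_r(0,p)-i\delta|\le2\delta$ on this event. We have thus found a subwindow on which the variance of $h_r(0,p)$ is at most $5\delta^2$.

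Let $(p_i)$ be dense in $\R^N$. For each $j$ we apply this successively to $p_1,\dots,p_j$, with $\delta=1/j$. We get indices $n_1<n_2<\dots$ and scales in $I_{n_j}$ along which the variance of $h_r(0,p_i)$ tends to $0$ for every $i$. By \eqref{hbound} and \eqref{hlip}, the means of $h_r(0,\cdot)$ converge locally uniformly along a subsequence, and the limit has the required property.
\end{proof}

\section{Defects and traps}\label{defects}

In this section we fix two levels $a_0<b_0$. We choose $P$ such that $F(x,p,0)>b_0$ for $|p|\ge P$, and we define all classes with $\kappa=\kappa_P$.

We divide the momentum space by a regular grid into closed cubes, called {\em tiles}. We take them so small that every limit Hamiltonian oscillates by less than $b_0-a_0$ on each tile meeting $B_P$. A {\em partition} is a splitting of the tiles into two families, whose unions we denote by $\A$ and $\B$. It is {\em admissible} if some limit Hamiltonian $G$ satisfies
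\[
G<b_0\ \text{ on }\A,\qquad G>a_0\ \text{ on }\B.
\]
In this case $\A\subset B_P$. Admissible partitions exist: take any $G$ given by Theorem \ref{limit}, and put in $\A$ the tiles that meet $\{G\le a_0\}$. The {\em complexity} of an admissible partition is the number of pairs of intersecting tiles lying in different families. It is finite.

{\em We fix an admissible partition $(\A,\B)$ of minimal complexity}, and a corresponding $G$. By compactness, and because $G\ge b_0$ outside $B_P$, there are $\gamma>0$ and $a_0<a<b<b_0$ such that $G\le b-2\gamma$ on $\A$ and $G\ge a+2\gamma$ on $\B$. We set
\[
\mathfrak S:=\{\Cl^+_{b,p}:p\in\A\}\cup\{\Cl^-_{a,p}:p\in\B\cap B_\kappa\},\qquad\Lambda(z,r):=\inf_{\Cl\in\mathfrak S}\Lambda_\Cl(z,r).
\]
By \eqref{tilt} the infimum can be taken over countably many classes, so $\Lambda(z,r)$ is attached to $Q_r(z)$. Applying Lemma \ref{htorate}(i) to a fine finite net of momenta, and then \eqref{tilt}, we find $\rho>0$ such that
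\begin{equation}\label{seed}
\liminf_{r\to+\infty,\ r\in\N}\PP\big(\Lambda(0,r)<3\rho\big)=0.
\end{equation}
This value of $\rho$ is kept from now on.

\begin{definition}
Let $r,d\in\N$. A point $z\in r\Z^N$ is a {\em defect} at scale $r$ if $\Lambda(z,r)<\rho$. It is a {\em $d$--trap} at scale $r$ if there are $\Cl\in\mathfrak S$ and $f\in\Cl(B_{dr}(z))$ with $f\ge f(z)$ on $\partial B_{dr}(z)$. We write $\pi(r)$ for the probability that $0$ is a defect at scale $r$.
\end{definition}

Being a $d$--trap is a closed condition on $F$, so it defines an event in $\F(B_{dr}(z))$. The next lemma is deterministic. It is the only place where the minimality of the partition is used.

\begin{lemma}\label{nosequence}
There do not exist a limit Hamiltonian $G'$, points $\omega_n\in\Omega$, diverging integers $r_n,d_n$ and numbers $R_n$, with $s_n:=d_nr_n=o(R_n)$, such that in the medium $\omega_n$:
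\begin{itemize}
\item[\em(a)] $\sup_{B_{R_n}\times B_P}|h_{R_n}-G'|\to0$;
\item[\em(b)] no two defects $z,z'\in B_{R_n}$ at scale $r_n$ satisfy $\ell r_n\le|z-z'|\le4s_n$;
\item[\em(c)] there is a $d_n$--trap $z_n$ at scale $r_n$ with $|z_n|=o(R_n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that they exist. We pass to subsequences freely, each one being extracted from the previous one.

Let $|x_n|=o(R_n)$ and $0<t\le1$, and let $w_n$ be a $\kappa$--Lipschitz $b$--supersolution on $B_{ts_n}(x_n)$ in the medium $\omega_n$. Along a subsequence, the functions
\[
x\mapsto\big(w_n(x_n+s_nx)-w_n(x_n)\big)/s_n
\]
converge uniformly on $B_t$ to some $W$, which we call the {\em profile} of $w_n$ at $x_n$. If $D^-W(0)$ is nonempty, we call it a {\em well}. Starting from $a$--subsolutions and taking the superdifferential of the profile, we get a {\em peak}. Wells and peaks are compact convex subsets of $B_\kappa$.

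\smallskip
{\em Step 1. If $K$ is a well and $p\in\A$, or if $K$ is a peak and $p\in\B\cap B_\kappa$, then}
\begin{equation}\label{swallow}
\dist(p,K)<\rho\quad\Longrightarrow\quad B_\rho(p)\subset K.
\end{equation}
We treat a well $K=D^-W(0)$. Put $f=W-\langle p,\cdot\rangle$ and fix $\dist(p,K)<\rho'<\rho''<\rho$. By (b), the defects in $B_{2s_n}(x_n)$ form a set of diameter at most $\ell r_n=o(s_n)$. After rescaling, and along a subsequence, they accumulate at one point at most. We decrease $t$ so that this point is not in $B_t\setminus\{0\}$ and $f>-\rho't$ on $\partial B_t$.

Let $x\ne0$ be interior to $B_t$. Using chains of scale $r_n$ and rate $\rho$ and passing to the limit, we find for every small $t'>0$ a point $x'\in\partial B_{t'}(x)$ with $f(x')\le f(x)-\rho t'$. Hence, whatever $y$ is, the function $f+\rho''|\cdot-y|$ has no local minimum at $x$. If $2\rho''|y|\le(\rho''-\rho')t$, its values on $\partial B_t$ exceed
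\[
-\rho't+\rho''(t-|y|)\ge\rho''|y|,
\]
which is its value at $0$. So its minimum on $B_t$ is attained at $0$. Evaluating at $y$ we get $f(y)\ge\rho''|y|$ for all small $y$. Thus $B_{\rho''}(p)\subset K$, and \eqref{swallow} follows because $K$ is closed.

As a consequence, the boundary of a well does not meet $\A$, and so lies in $\B\cap B_\kappa$. A connected component of $\A$ that meets a well is therefore contained in its interior. Likewise the boundary of a peak lies in $\A$, and a component of $\B$ that meets a peak is contained in its interior.

\smallskip
{\em Step 2. Every $q\in B_\kappa$ with $G'(q)>b$ lies in a well, and every $q$ with $G'(q)<a$ lies in a peak.}

In the first case put $w_n=u_{R_n}(\cdot,q)$ if $|q|\le P$, and $w_n=\langle q,\cdot\rangle$ otherwise. By (a) and the choice of $P$, for large $n$ this is a $\kappa$--Lipschitz $b$--supersolution on $B_{R_n}$, and
\begin{equation}\label{flat}
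\osc_{B_{R_n}}\big(w_n-\langle q,\cdot\rangle\big)\le\delta_n^2R_n\qquad\text{with }0<\delta_n\to0.
\end{equation}
A minimizer $x_n$ of $w_n-\langle q,\cdot\rangle+\delta_n|\cdot|$ on $B_{R_n}$ satisfies $|x_n|\le\delta_nR_n$. The profile $W$ of $w_n$ at $x_n$ satisfies $W\ge\langle q,\cdot\rangle$, so $q\in D^-W(0)$.

In the second case $|q|\le P$, the function $u_{R_n}(\cdot,q)$ is an $a$--subsolution on $B_{R_n}$ satisfying \eqref{flat}, and we argue symmetrically.

\smallskip
{\em Step 3. If $K$ is a well and $G'(q)<a$ for some $q\in\Int K$, then some peak contains $K+B_\rho$. If $K$ is a peak and $G'(q)>b$ for some $q\in\Int K$, then some well contains $K+B_\rho$.}

Let $K=D^-W(0)$, where $W$ is the profile of $w_n$ at $x_n$, and let $u_n=u_{R_n}(\cdot,q)$. By shrinking $K$ slightly towards $q$ and approximating, we find a strictly convex body $K_0\subset\Int K$ such that $q\in\Int K_0$ and every point of $\partial K_0$ is at distance less than $\rho$ from $\partial K$. Write $\sigma=\sigma_{K_0}$, and let $y_n$ maximize
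\[
y\mapsto u_n(y)-\sigma(y-x_n)\qquad\text{on }B_{R_n}.
\]
We have $\sigma\ge\langle q,\cdot\rangle+c|\cdot|$ for some $c>0$, so \eqref{flat} for $u_n$ gives $|y_n-x_n|=o(R_n)$. Put $t_n=|y_n-x_n|/s_n$.

Suppose that $t_n\to0$ along a subsequence. Then the profile $U$ of $u_n$ at $x_n$ satisfies $U\le\sigma$. By \eqref{subdiff} and $K_0\subset\Int K$, we have $W>\sigma$ on a small sphere $\partial B_{t'}$. So $U-W$ is negative on that sphere and vanishes at $0$. For large $n$, this contradicts Lemma \ref{strict} for $u_n$ and $w_n$ on $B_{t's_n}(x_n)$.

We may thus assume that $t_n\ge c'>0$ and that $e_n:=(y_n-x_n)/|y_n-x_n|$ converges to some $e$. For $|x|<c'$, maximality and convexity give
\[
\frac{u_n(y_n+s_nx)-u_n(y_n)}{s_n}\le\sigma(t_ne_n+x)-\sigma(t_ne_n)\le\langle D\sigma(e_n+x/t_n),x\rangle.
\]
Since $D\sigma$ is continuous at $e$, the profile of $u_n$ at $y_n$ has a superdifferential $K'$ at $0$ which contains $D\sigma(e)\in\partial K_0$. So $K'$ is a peak, and the set
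\[
\{p\in\partial K:\ \dist(p,K')<\rho\}
\]
is nonempty and open in $\partial K$. Since $\partial K\subset\B\cap B_\kappa$, by \eqref{swallow} it coincides with the closed set $\{p\in\partial K:B_\rho(p)\subset K'\}$. As $N\ge2$, $\partial K$ is connected. Hence $\partial K+B_\rho\subset K'$, and $K+B_\rho\subset K'$ by convexity.

The second assertion is proved in the same way, by minimizing $w_n(y)+\sigma(x_n-y)$ with $w_n$ as in Step 2.

All wells and peaks lie in $B_\kappa$, so the two assertions cannot be applied alternately forever. We deduce:
\begin{equation}\label{onesided}
\text{if $K$ is a well or a peak, then $G'\ge a$ on $\Int K$ or $G'\le b$ on $\Int K$.}
\end{equation}

\smallskip
{\em Step 4. We construct a simpler admissible partition.}

Every component $E$ of $\A$ or of $\B$ satisfies $G'\le b$ on $E$ or $G'\ge a$ on $E$. Indeed, if $E$ is a component of $\A$ and $G'>b$ somewhere on $E$, then $E$ lies in the interior of a well by Steps 1 and 2, and \eqref{onesided} applies. Components of $\B$ are treated symmetrically.

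Next we show that some component can change side, in the sense that $G'\ge a$ on a component of $\A$ or $G'\le b$ on a component of $\B$. By symmetry, we may assume that the traps in (c) are due to classes $\Cl^+_{b,p_n}$, with $p_n\to p\in\A$. We obtain a profile $W$ on $B_1$ such that $W-\langle p,\cdot\rangle$ is nonnegative on $\partial B_1$ and vanishes at $0$. This function has a minimum at an interior point $\bar x$. Recentering at $z_n+s_n\bar x$, we get a well $K$ containing $p$. The component $E$ of $\A$ that contains $p$ lies in $\Int K$.

If $G'\ge a$ on $E$, then $E$ can change side. If not, Step 3 gives a peak $K'\supset K+B_\rho$. It meets the component $E'$ of $\B$ that contains $\partial K$, so $E'\subset\Int K'$. Since $G'<a$ at some point of $E\subset\Int K'$, \eqref{onesided} gives $G'\le b$ on $E'$. So $E'$ can change side.

We now reassign the tiles, keeping each component together. A component may go to $\A'$ only if $G'\le b$ on it, and to $\B'$ only if $G'\ge a$ on it. We make at least one component change side. The partition $(\A',\B')$ is admissible, since $a_0<a$ and $b<b_0$.

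Intersecting tiles of the same family belong to the same component, so they stay together. The tiles that change side form a nonempty finite set, as they lie in $\A\cup\A'\subset B_P$. One of them therefore intersects a tile that does not change side. These two tiles were in different families and are now in the same one. The complexity has strictly decreased, against minimality.
\end{proof}

We deduce that traps are almost as rare as pairs of separated defects.

\begin{prop}\label{rare}
Let $\nu\in(0,1)$. For every sufficiently large integer $d$ there is $C$ such that, for all integers $r\ge d$,
\[
\PP(0\text{ is a $d$--trap at scale }r)\le C\big(\pi(r)^2+(\log r)^{-\beta}\big)^\nu.
\]
\end{prop}

\begin{proof}
If not, there are integers $3\le d_n\to+\infty$ such that, for any prescribed constants $C_n$, we can find $r_n\ge d_n$ with
\begin{equation}\label{frequent}
t_n:=\PP(0\text{ is a $d_n$--trap at scale }r_n)>C_n\big(\pi(r_n)^2+(\log r_n)^{-\beta}\big)^\nu.
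\end{equation}
We will take $C_n$ large in terms of $n$ and $d_n$. Put $s_n=d_nr_n$. For a multiple $R$ of $s_n$, let $T(R)$ be the probability that $Q_R(0)$ contains a $d_n$--trap at scale $r_n$. This event is attached to $Q_R(0)$, and
\[
T(R)\ge t_n\ge C_n(\log r_n)^{-\beta}.
\]

Fix $k\in\N$ with $k^N/2\ge(k\ell)^{\nu N}$. The cube $Q_{k\ell R}(0)$ contains $k^N$ translates of $Q_R(0)$ with corners in $\ell R\Z^N$. The Bonferroni inequality and \eqref{product} give
\[
T(k\ell R)\ge k^NT(R)-k^{2N}\big(T(R)^2+C(\log r_n)^{-\beta}\big),
\]
with $C$ independent of $n$ and $R$. If $C_n\ge4k^NC$, it follows that
\[
T(k\ell R)\ge(k\ell)^{\nu N}T(R)\qquad\text{as long as }T(R)\le1/(4k^N).
\]
Let $L_n$ be the first scale of the form $s_n(k\ell)^j$, $j\ge0$, at which $T>1/(4k^N)$. Then $(L_n/s_n)^{\nu N}t_n\le1$.

By Theorem \ref{limit}, a limit Hamiltonian $G'$ is attained along a subsequence at scales $R_n\in[nL_n,n^2L_n]$. We check the conditions of Lemma \ref{nosequence}. The supremum in (a) tends to $0$ in probability. The cube $Q_{L_n}(0)$ contains a trap with probability at least $1/(4k^N)$, and $L_n=o(R_n)$. Finally, by a union bound, \eqref{product} and \eqref{frequent}, the probability that (b) fails is at most
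\[
C(d_n)\Big(\frac{R_n}{s_n}\Big)^N\big(\pi(r_n)^2+(\log r_n)^{-\beta}\big)\le C(d_n)\,n^{2N}C_n^{-1/\nu},
\]
where $C(d_n)$ does not depend on $r_n$ or $C_n$. This tends to $0$ if $C_n$ grows fast enough. So we can choose $\omega_n$ satisfying (a), (b) and (c), which is impossible.
\end{proof}

\section{Final results}\label{final}

We now assume $\beta>N$. We first show, in the setting of Section \ref{defects}, that the estimate \eqref{seed} propagates to all larger scales.

\begin{prop}\label{summable}
There are integers $r_0,M\ge3$ such that $\sum_k\pi(r_0M^k)<+\infty$.
\end{prop}

\begin{proof}
Since $\beta>N$, we can choose $\mu>N$, $\theta>1$ and $\nu\in(1/2,1)$ with $\theta\mu<\nu\beta$. We fix $d$ for which Proposition \ref{rare} holds and $\rho(d-2\ell)\ge4\ell\kappa$. The parameters $M\ge d+2\ell$, $L$, $\delta$ and $r_0\ge d$ will be chosen later, in this order. Set
\[
r_k=r_0M^k,\qquad\delta_k=\delta(k+1)^{-\theta},\qquad\rho_k=3\rho-L\sum_{j<k}\delta_j,
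\]
where $\delta$ is so small that $L\sum_j\delta_j\le\rho$. For $z\in r_k\Z^N$ we define
\[
X_k(z):=\min\big\{\rho,\ (\rho_k-\Lambda(z,r_k))^+\big\}.
\]
If $X_k(z)<\rho$, then $\Lambda(z,r_k)\ge\rho_k-X_k(z)>\rho$. So $\pi(r_k)\le\PP(X_k(0)\ge\rho)$, and it suffices to prove
\begin{equation}\label{induction}
\PP(X_k(0)\ge t)\le(\delta_k/t)^\mu\qquad\text{for all }t>0,\ k\ge0.
\end{equation}

\smallskip
{\em Step 1.} Write $r=r_k$ and $R=r_{k+1}$. Let $Z$ be the set of $z\in r\Z^N$ such that $Q_r(z)$ is within distance $R$ of $Q_R(0)$. It has at most $(4M)^N$ elements. Let $z_*$ maximize $X_k$ on $Z$, and put
\[
X'=X_k(z_*),\qquad X''=\max\{X_k(z):\ z\in Z,\ |z-z_*|\ge\ell r\}.
\]
We claim that, if $X''<\rho$ and $z_*$ is not a $d$--trap at scale $r$, then
\begin{equation}\label{recursion}
\Lambda(0,R)\ge\rho_k-X''-C_1X'/M,\qquad C_1:=(2\kappa+3\rho)(d+2\ell)/\rho.
\end{equation}

Let $\Cl\in\mathfrak S$, $x\in Q_R(0)$ and $f\in\Cl(B_{2R}(x))$. Put $\eta=\rho_k-X''\in(\rho,3\rho]$ and $E=B_{2\ell r}(z_*)$. It is enough to find $y$ with $R\le|y-x|\le2R$ and
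\begin{equation}\label{goal}
f(x)-f(y)\ge\eta|y-x|-C_1X'r.
\end{equation}
Steps of scale $r$ and rate $\eta$ are available from every point of $B_R(x)\setminus E$. We run such a chain from $x$. If it never has to make a step from $E$, then \eqref{goal} holds. Otherwise let $x'$ be its first vertex in $E$.

Suppose $X'<\rho$. Then steps of rate $\rho_k-X'\ge\eta-X'>0$ are available from all points of $B_R(x)$. We continue the chain to its endpoint $y$, using rate $\eta$ outside $E$. Let $x''$ be the vertex reached by the last step that starts in $E$. Then $|x''-x'|\le(4\ell+2)r\le C_1r$ and
\[
f(x)-f(y)\ge\eta|x'-x|+(\eta-X')|x''-x'|+\eta|y-x''|.
\]
This gives \eqref{goal}.

Suppose $X'=\rho$. We have $B_{dr}(z_*)\subset B_{2R}(x)$, and $z_*$ is not a trap. So there is $x''\in\partial B_{dr}(z_*)$ with $f(x'')<f(z_*)$. We restart the chain from $x''$, stopping at once if $|x''-x|\ge R$. It cannot reach $E$, because at its first vertex in $E$ the value of $f$ would be smaller than
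\[
f(z_*)-\rho(d-2\ell)r\le f(z_*)-2\kappa\cdot2\ell r,
\]
whereas $f$ is $2\kappa$--Lipschitz. Its endpoint $y$ therefore satisfies
\[
f(x)-f(y)\ge\eta|x'-x|-2\kappa|x''-x'|+\eta|y-x''|.
\]
Since $|x''-x'|\le(d+2\ell)r$, we get \eqref{goal} again. This proves \eqref{recursion}.

\smallskip
{\em Step 2.} Assume \eqref{induction} for $k$. It suffices to consider $t\in(0,\rho]$. Put $t'=\min\{\rho,\ t/2+L\delta_k\}$, so that $t'\ge\max\{t/2,L\delta_k\}$. By \eqref{recursion}, if $X_{k+1}(0)\ge t$, then at least one of the following occurs:
\[
X'\ge Mt/(2C_1),\qquad X''\ge t',\qquad Z\text{ contains a $d$--trap at scale }r_k.
\]
In the second case $X_k\ge t'$ at two points of $Z$ that are at least $\ell r_k$ apart. Note that $(\delta_k/t')^{2\mu}\le L^{-\mu}(2\delta_k/t)^\mu$. By \eqref{product}, Proposition \ref{rare} and the induction hypothesis,
\begin{align*}
\PP(X_{k+1}(0)\ge t)\le{}&(4M)^N\Big(\frac{2C_1\delta_k}{Mt}\Big)^\mu\\
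&+C_2\Big[L^{-\mu}\Big(\frac{2\delta_k}t\Big)^\mu+\Big(\frac{\delta_k}\rho\Big)^{2\mu\nu}+(\log r_k)^{-\nu\beta}\Big],
\end{align*}
where $C_2$ depends on $M$ but not on $L,\delta,r_0,k$. We have $\delta_k\le2^\theta\delta_{k+1}$ and $\log r_k\ge k+\log r_0\ge k+2$. So the right--hand side, divided by $(\delta_{k+1}/t)^\mu$, is at most
\[
CM^{N-\mu}+CC_2\big[L^{-\mu}+\delta^{\mu(2\nu-1)}+\delta^{-\mu}(\log r_0)^{\theta\mu-\nu\beta}\big],
\]
with $C$ independent of $M,L,\delta,r_0,k$. We choose $M$ large, then $L$ large, then $\delta$ small. This quantity is then at most $1$ for all large $r_0$, which closes the induction. By \eqref{seed} we can also require $\PP(\Lambda(0,r_0)<3\rho)\le(\delta/\rho)^\mu$, and this gives \eqref{induction} for $k=0$.
\end{proof}

\begin{theorem}\label{cell}
Let $F$ be stationary, satisfy {\em (F1)--(F3)} and be logarithmically mixing of order $\beta>N$. There is a deterministic, coercive and locally Lipschitz function $\overline H:\R^N\to\R$ such that, almost surely,
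\[
\lim_{r\to+\infty}\ \sup_{x\in B_{Tr}}|h_r(x,p,\omega)-\overline H(p)|=0\qquad\text{for all }p\in\R^N,\ T>0.
\]
\end{theorem}

\begin{proof}
Fix $a_0<b_0$ and use the notation above. By Proposition \ref{summable} and the Borel--Cantelli Lemma, almost surely the following holds: for every $j\in\N$ and all large $k$, the ball $B_{r_{k+j}}$ contains no defect at scale $r_k$.

Given $j$ and a large $r$, take $k$ with $r_{k+j}\le r<r_{k+j+1}$ and apply Lemma \ref{ratetoh} with $s=r_k$ and $\eta=\rho$. For $p\in\A$ and any $T$, we get $h_r(\cdot,p)\le b+2\kappa M^{-j}$ on $B_{Tr}$ when $r$ is large. Letting $j\to+\infty$, we see that for $p\in\A$
\begin{equation}\label{upper}
\limsup_{r\to+\infty}\ \sup_{B_{Tr}}h_r(\cdot,p)\le b_0\qquad\text{for all }T,\text{ almost surely}.
\end{equation}
In the same way, using \eqref{hbound} when $|p|>P$, we see that for $p\in\B$
\begin{equation}\label{lower}
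\liminf_{r\to+\infty}\ \inf_{B_{Tr}}h_r(\cdot,p)\ge a_0\qquad\text{for all }T,\text{ almost surely}.
\end{equation}

So, for every $p$ and every pair $a_0<b_0$, one of \eqref{upper} and \eqref{lower} holds. Let $\overline H(p)$ be the infimum of the $b_0$ for which \eqref{upper} holds. It is finite by \eqref{hbound}. Taking $a_0<b_0<\overline H(p)$, we find that \eqref{lower} holds for every $a_0<\overline H(p)$. This proves the convergence for each fixed $p$. By \eqref{hlip} it holds for all $p$ on a single event of probability $1$, and $\overline H$ is locally Lipschitz. Coercivity follows from \eqref{hbound}.
\end{proof}

\begin{theorem}\label{main}
Let $N\ge2$. Let $A$ and $H$ be stationary and satisfy {\em (A)} and {\em (H1)--(H3)}, and let the medium be logarithmically mixing of order $\beta>N$. Then there is a deterministic, coercive and locally Lipschitz $\overline H$ with the following property. Almost surely, for every uniformly continuous $g$, the solution $u^\eps$ of \eqref{HJ} with $u^\eps(\cdot,0)=g$ converges locally uniformly on $\R^N\times[0,+\infty)$, as $\eps\to0$, to the solution of
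\[
\partial_tu+\overline H(Du)=0,\qquad u(\cdot,0)=g.
\]
\end{theorem}

\begin{proof}
By Proposition \ref{standard}, Theorem \ref{cell} applies. Fix $\omega$ for which its conclusion holds. By Theorem \ref{cauchy}(iii), it is enough to treat $g=\langle p,\cdot\rangle$. Then $u^\eps(x,t)=U(rx,rt)/r$, where $r=1/\eps$ and $U=u^1$.

Fix $T>0$ and $\zeta\in(0,1)$, and let $C_0$ bound $|h_r(\cdot,p)|$. Take a smooth $\psi_0:\R^N\to[0,1]$, equal to $0$ on $B_1$ and to $1$ outside $B_2$. For large $r$,
\[
\psi(x):=\zeta+2C_0\psi_0(\zeta x/r)\ge|h_r(x,p)-\overline H(p)|\qquad\text{on }\R^N.
\]
For $t\le Tr$, the first and second space derivatives of $(r+t)\psi$ are bounded by a constant times $\zeta$. By (A), (H3) and the Lipschitz bound on $u_r$, there is $C$ independent of $r$ and $\zeta$ such that
\[
U^\pm(x,t):=u_r(x,p)+(r-t)\overline H(p)\pm\big((r+t)\psi(x)+C\zeta t\big)
\]
are a supersolution and a subsolution of \eqref{HJ} with $\eps=1$ on $\R^N\times[0,Tr]$. At $t=0$ we have $U^-\le g\le U^+$. Hence $U^-\le U\le U^+$ by Theorem \ref{cauchy}(ii). It follows that
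\[
|u^\eps(x,t)-\langle p,x\rangle+t\overline H(p)|\le(2+T+CT)\,\zeta\qquad\text{on }B_{1/\zeta}\times[0,T]
\]
for all small $\eps$. As $\zeta$ and $T$ are arbitrary, the proof is complete.
\end{proof}

We close by showing that some quantitative mixing is needed. The medium below is a thinned version of those in \cite{FFZ,FS,Z}, and the barriers are modeled on those of \cite{FFZ}.

\begin{example}\label{example}
For every $N\ge2$ we construct a medium which is logarithmically mixing of order $1$, satisfies all the other hypotheses of Theorem \ref{main}, and does not homogenize. Write $x=(x_1,x')\in\R\times\R^{N-1}$. Let $A$ be the identity and
\[
H(x,p,\omega)=\max\{|p_1|-|p'|,\ |p|^2-20\}-V(x,\omega).
\]
The maximum equals $|p_1|-|p'|$ on $B_4$. To define $V$, consider for $j\ge1$ the sets
\[
O_j=\begin{cases}\{|x_1|\le12N,\ |x'|\le8\cdot2^j\}&\text{if $j$ is odd},\\ \{|x'|\le12N,\ |x_1|\le8\cdot2^j\}&\text{if $j$ is even},\end{cases}
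\]
and independent Poisson processes $\Pi_j$ in $\R^N$ of intensity $2^{-jN}/j$. We call $y+O_j$, for $y\in\Pi_j$, a {\em body} of index $j$. Starting from $V_0=0$, we set
\[
V_j=\begin{cases}\min\{V_{j-1},\ \dist(\cdot,\Pi_j+O_j)-1\}&\text{if $j$ is odd},\\ \max\{V_{j-1},\ 1-\dist(\cdot,\Pi_j+O_j)\}&\text{if $j$ is even}.\end{cases}
\]
These functions are $1$--Lipschitz with values in $[-1,1]$, and a body only affects points within distance $2$ of it. For $1\le r\le C2^j$, the expected number of bodies of index $j$ within distance $2$ of $B_r$ is at most
\begin{equation}\label{count}
C\,r\,2^{-j}/j.
\end{equation}
So, almost surely, $(V_j)$ is eventually constant on every ball. We call the limit $V$.

A body within distance $2$ of both $B_r$ and the complement of $B_{2r}$ has $2^j\ge r/C$. By \eqref{count}, one exists with probability at most $C/\log r$. After deleting these bodies, the restrictions of $V$ to the two sets are independent. Hence Definition \ref{mixing} holds with $\beta=1$.

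The events $\{\Pi_j\cap B_{2^j/20}\ne\emptyset\}$ are independent and have probability at least $c/j$. Given $j_0$, there is thus almost surely a first odd $j\ge j_0$ for which this event occurs. Conditionally on its value, by \eqref{count}, the corresponding body is affected by a body of higher index with probability at most $C/j_0$. So, almost surely, for infinitely many odd $j$ there is $y\in B_{2^j/20}$ with $V=-1$ on $y+O_j$. Likewise $V=1$ on such a set for infinitely many even $j$.

Let $U$ solve \eqref{HJ} with $\eps=1$ and zero initial datum. Put $[z]=\sqrt{(12N)^2+|z|^2}$. For an odd $j$ as above, let $T=2^j$ and
\[
U^+(x,t)=-\frac t2+3[x_1-y_1]+\frac t{4T}[x'-y'],\qquad0\le t\le T.
\]
We have $|DU^+|\le4$, $|D_{x'}U^+|\le1/4$ and $\Delta U^+\le1/4$. Therefore
\[
\partial_tU^+-\Delta U^++H(x,DU^+)\ge-1+\frac{|x'-y'|}{4T}+\frac{3|x_1-y_1|}{[x_1-y_1]}-V(x).
\]
The right--hand side is nonnegative, because $V=-1$ on $y+O_j$, while outside this set one of the two fractions is at least $2$. So $\min\{U^+,t\}$ is a bounded supersolution, and
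\[
U(0,T)\le U^+(0,T)\le-T/4
\]
if $j$ is large. For even $j$, the subsolution $\frac t2-3[x'-y']-\frac t{4T}[x_1-y_1]$ gives $U(0,T)\ge T/4$ in the same way. We conclude that, almost surely,
\[
\liminf_{\eps\to0}u^\eps(0,1)\le-\tfrac14<\tfrac14\le\limsup_{\eps\to0}u^\eps(0,1).
\]
\end{example}

\appendix
\section{}

We prove here Lemmas \ref{strict} and \ref{hlemma} and Proposition \ref{standard}. The arguments are standard. In particular, the gradient bound is obtained by the weak Bernstein method, as in \cite{AT15}.

Put $\chi(x)=\sqrt{1+|x|^2}$. We use the following form of \cite[Theorem 3.2]{CIL}. Let $u$ be upper and $w$ lower semicontinuous, and let $\varphi$ be of class $C^2$. Suppose that
\begin{equation}\label{doubling}
u(x)-w(y)-\varphi(x-y)-\theta\chi(x)
\end{equation}
has an interior local maximum at $(\hat x,\hat y)$, and put $q=D\varphi(\hat x-\hat y)$. If $k>0$ and $k\ge3\|D^2\varphi(\hat x-\hat y)\|$, there are $X,Y$ satisfying \eqref{matrix} such that $(q+\theta D\chi(\hat x),X)$ is in the closed superjet of $u$ at $\hat x$ and $(q,Y)$ is in the closed subjet of $w$ at $\hat y$.

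\begin{proof}[Proof of Lemma \ref{strict}]
We may take the center at $0$. For $\rho\le1$, we maximize \eqref{doubling} on $B_r\times B_r$ with $\varphi(z)=|z|^2/(2\rho)$ and $\theta=2\rho$. Then $|\hat x-\hat y|\le2\kappa\rho$. If both points are interior, (F2) gives $\gamma\le C\rho$, where $C$ depends only on $\kappa$ and $F$. We fix $\rho$ so that this is false. Then one of the two points, say $z$, lies on $\partial B_r$, and
\[
(u-w)(z)\ge u(\hat x)-w(\hat y)-2\kappa^2\rho\ge(u-w)(0)+2\rho(r-2\kappa-1)-2\kappa^2\rho.
\]
The assertion follows with $\bar r=2(1+\kappa)^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hlemma}]
Let $v$ be a bounded Lipschitz subsolution of \eqref{discount}, and let $v'$ be a bounded Lipschitz supersolution with $p'$ in place of $p$. We maximize \eqref{doubling} for $v,v'$ with $\varphi(z)=|z|^2/(2\eps)$. Then $|\hat x-\hat y|\le C\eps$, and (F2) gives
\[
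\big(v(\hat x)-v'(\hat y)\big)/r\le C\big((\eps+\theta+|p-p'|)^2/\eps+\eps+\theta+|p-p'|\big).
\]
Here $C$ depends only on $F$ and on bounds for $|p|$, $|p'|$ and the Lipschitz constants. Letting $\theta\to0$ and optimizing in $\eps$, we get
\[
\sup(v-v')\le Cr|p-p'|.
\]
This proves uniqueness and \eqref{hlip}. Comparison with constants gives \eqref{hbound}. By uniqueness $h_r$ is stationary. By uniqueness, compactness and stability it depends continuously on $F(\cdot,\cdot,\cdot,\omega)$, so it is measurable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{standard}]
Condition (F1) is clear. For (F2), apply \eqref{matrix} to the columns of $\Sigma(x)$ and $\Sigma(y)$ and sum. This gives
\[
\tr(A(x)X)-\tr(A(y)Y)\le k|\Sigma(x)-\Sigma(y)|^2+\theta|\Sigma(x)|^2,
\]
and we conclude by (H2) and (H3). The same computation allows $\Sigma$ to depend on $p$ in a Lipschitz way, and (F2) is preserved by suprema and infima of families with common constants. So (F2) also holds for quasilinear and Isaacs operators.

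We turn to (F3). Let $|p|\le P$ and $C_0=\Gamma(1+P^\alpha)$. The constants $\pm C_0r$ are a supersolution and a subsolution of \eqref{discount}. Perron's method \cite[Section 4]{CIL} gives $v$ with $|v|\le C_0r$ whose semicontinuous envelopes $v^*$ and $v_*$ are a subsolution and a supersolution. It suffices to prove
\[
v^*(x)-v_*(y)\le L|x-y|\qquad\text{for all }x,y,
\]
with $L$ depending only on $P,\alpha,\Gamma$.

Suppose that this fails, and take $\varphi(z)=L\sqrt{\eps^2+|z|^2}$. For all small $\eps$ and $\theta\le\eps$, the maximum of \eqref{doubling} for $v^*,v_*$ exceeds a fixed $\delta>0$. Put $t=|\hat x-\hat y|$. We have $t\le2C_0r/L$ and $|q|\le L$, and we can take $k=3L/\sqrt{\eps^2+t^2}$. If $t\le\eps$, then (F2) gives $\delta/r\le C(L)\eps$. We fix $\eps$ so small that this is false. Then $t>\eps$, and hence $|q|\ge L/\sqrt2$, for all small $\theta$.

Let $\varsigma=1+2\Gamma^2t$. We apply \eqref{matrix} to the columns of $\sqrt\varsigma\,\Sigma(\hat x)$ and $\Sigma(\hat y)$. As $\theta\to0$, we get
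\[
\varsigma\tr(A(\hat x)X)-\tr(A(\hat y)Y)\le CLt+o(1),
\]
where, from now on, $C$ depends only on $P,\alpha,\Gamma$. By the viscosity inequalities and $v^*(\hat x)>v_*(\hat y)$, the left--hand side is at least
\[
2\Gamma^2t\,\big(H(\hat x,p+q)-C_0\big)-\Gamma(1+|p+q|^\alpha)\,t-o(1)\ge t\,\big(\Gamma|p+q|^\alpha-C\big)-o(1).
\]
Dividing by $t>\eps$ and letting $\theta\to0$, we obtain $(L/\sqrt2-P)^\alpha\le C(1+L)$ whenever $L\ge\sqrt2P$. Since $\alpha>1$, this is false for large $L$. So (F3) holds with $\kappa_P=L+P$.
\end{proof}

\end{document}
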